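\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sF}{{\mathcal F}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\val}{val}

\begin{document}
\title{The values of Massey products over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

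\begin{abstract}
Let $K$ be a global field and $p$ a prime different from its characteristic. J.~Min\'a\v{c} and N.~D.~T\^an proved that every defined triple Massey product over $K$ contains $0$. Y.~Harpaz and O.~Wittenberg proved the same for products of any length over number fields. We compute the whole product: for every $n\geq3$, a defined $n$-fold Massey product is the subgroup of $H^2(G_K,\F_p)$ formed by the classes which vanish at an explicit set of places. We also show that a product which is defined with ramification restricted to a finite set $S$ contains $0$ once at most six places are added to $S$, whatever its length. For triple products two places suffice, and this bound is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Massey products are higher cohomology operations which become available when certain cup products vanish. In topology they detect, for example, that the Borromean rings are linked. Unlike a cup product, a Massey product is a set of cohomology classes, one for each defining system. (The definition is recalled in Section~\ref{sec:review}.) In Galois cohomology these classes are obstructions to embedding problems for groups of unipotent matrices. Most work on the subject asks whether the set contains $0$. In this paper we determine the set itself over all global fields.

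Throughout, $p$ is a prime number, $n\geq3$ is an integer, and $K$ is a global field of characteristic different from $p$, with absolute Galois group $G_K$. (In characteristic $p$ one has $H^2(G_K,\F_p)=0$.) We write $\zeta_p$ for a primitive $p$-th root of unity, and we do not assume that $\zeta_p\in K$. Our starting point is the following theorem of J.~Min\'a\v{c} and N.~D.~T\^an. Its case $p=2$ is due to M.~J.~Hopkins and K.~G.~Wickelgren \cite{HoW}.

\begin{thm}[{\cite[Theorem 1.3]{MT1}}]\label{thm:MT}
If $\zeta_p\in K$, then every defined triple Massey product of elements of $H^1(G_K,\F_p)$ contains $0$.
\end{thm}

This was later extended to all fields \cite{Ma,EM2,MT3}. Min\'a\v{c} and T\^an conjectured the same statement for all $n$ \cite{MT2,MT3}. For $n=4$ and $p=2$ it was proved over number fields in \cite{GMT} and over all fields in \cite{MS}. For $n=4$ and odd $p$ it has recently been disproved \cite{MTT}. Over number fields Y.~Harpaz and O.~Wittenberg established it in full.

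\begin{thm}[{\cite[Theorem 1.3]{HaW}}]\label{thm:HW}
If $K$ is a number field, then every defined $n$-fold Massey product of elements of $H^1(G_K,\F_p)$ contains $0$.
\end{thm}

We strengthen these theorems in two ways. First we find all the other elements of the product.

\begin{defn}\label{def:rigid}
Let $\chi_1,\ldots,\chi_n\in H^1(G_K,\F_p)$. A place $v$ of $K$ is \emph{rigid} if $\chi_1$ and $\chi_n$ vanish at $v$ and one of the following holds:
\begin{enumerate}
\item $n=3$;
\item $v$ is finite, $v\nmid p$, and none of $\chi_2,\ldots,\chi_{n-1}$ vanishes at $v$;
\item $v$ is real, and no two consecutive terms of $\chi_2,\ldots,\chi_{n-1}$ both vanish at $v$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:main}
Let $\chi_1,\ldots,\chi_n\in H^1(G_K,\F_p)$. If $\langle\chi_1,\ldots,\chi_n\rangle$ is defined, then
\[
\langle\chi_1,\ldots,\chi_n\rangle=\{\alpha\in H^2(G_K,\F_p):\ \alpha_v=0\text{ for every rigid place }v\}.
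\]
\end{thm}

A triple product is a coset of $\chi_1\cup H^1+H^1\cup\chi_3$, and for $n=3$ and $\zeta_p\in K$ the theorem follows from \cite{MT1} and \cite[Section 4]{EM1}. For $n\geq4$ the value depends non-linearly on the defining system, so there is no formal reason for the product to be a coset.

\begin{cor}\label{cor:Hasse}
A defined product $\langle\chi_1,\ldots,\chi_n\rangle$ is a subgroup of $H^2(G_K,\F_p)$. A class $\alpha$ belongs to it if and only if $\alpha_v$ belongs to the corresponding product over $K_v$ for every place $v$.
\end{cor}

Secondly we control ramification. For a finite set $S$ of places, let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$. (Real places outside $S$ are required to remain real.) Massey products for $G_S$ need not contain $0$. They are related to R\'edei symbols and to Milnor invariants of primes \cite{Mo,Vo}; see \cite{HLM} for some groups with restricted ramification in which they do vanish. The number of further places needed to make them vanish turns out to be bounded independently of $K$, $S$, $p$ and $n$.

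\begin{thm}\label{thm:ram}
Let $S$ be a finite set of places and let $\chi_1,\ldots,\chi_n\in H^1(G_S,\F_p)$. Assume that $\langle\chi_1,\ldots,\chi_n\rangle$ is defined for $G_S$. Then there is a set $T$ of finite places such that the product contains $0$ for $G_{S\cup T}$ and
\[
|T|\leq\begin{cases}2&\text{if $n=3$ or $\zeta_p\notin K$,}\\ 4&\text{if $p=2$,}\\ 6&\text{in all cases.}\end{cases}
\]
The set $T$ can be chosen disjoint from any given finite set of places.
\end{thm}

The bound for $n=3$ is optimal (Proposition~\ref{prop:sharp}). We do not know the optimal bound for $n\geq4$.

\begin{cor}\label{cor:tame}
Every defined $n$-fold Massey product of $\F_p$-valued characters of the Galois group of the maximal tamely ramified extension of $K$ contains $0$.
\end{cor}

For number fields with $\zeta_p\notin K$, a stronger form of this corollary was proved by C.~Maire, J.~Min\'a\v{c}, R.~Ramakrishna and N.~D.~T\^an \cite{MMRT}.

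Let us compare the methods. The proof of Theorem~\ref{thm:MT} uses an embedding problem with abelian kernel. Poitou--Tate duality reduces its local-global principle to the vanishing of a group $H^1_*$. The proof of Theorem~\ref{thm:HW} instead uses the Brauer--Manin obstruction on a homogeneous space with supersolvable stabilizer.

We follow the first method and do not use Theorem~\ref{thm:HW}. For $n\geq4$ the relevant group $H^1_*$ depends on the defining system. We show that it has dimension at most one when the system has large image, and that a place with a suitable kind of ramification detects the remaining class. We then construct, one column at a time, defining systems with these properties and with prescribed behaviour at finitely many places. As in the Scholz--Reichardt method and the local plans of \cite{MMRT}, local solutions are carried along during the construction. As in \cite{HaW}, only the first three diagonals are subject to a global constraint. Theorem~\ref{thm:ram} uses the same cohomological computation, together with a count of the places needed to kill a dual Selmer group.

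\section{Massey products and unipotent matrices}\label{sec:review}

All homomorphisms and cochains are continuous. Let $\U$ be the group of upper triangular unipotent matrices over $\F_p$, with rows and columns numbered $0,\ldots,n$. Let $E_{ij}$ be the matrix units, let $Z$ be the subgroup generated by $1+E_{0n}$, and put $\bar\U=\U/Z$. Let $N\subset\bar\U$ be the subgroup of matrices whose first superdiagonal is zero.

Let $G$ be a profinite group and $\chi_1,\ldots,\chi_n\in H^1(G,\F_p)$. A \emph{defining system} is a homomorphism $\rho\colon G\to\bar\U$ with $\rho_{i-1,i}=\chi_i$ for all $i$. Its \emph{value} is
\[
\val(\rho)=\Big[\sum_{i=1}^{n-1}\rho_{0i}\cup\rho_{in}\Big]\in H^2(G,\F_p).
\]
By Dwyer's theorem \cite[Theorem 2.4]{Dwy}, $\langle\chi_1,\ldots,\chi_n\rangle$ is the set of these values, and $\val(\rho)=0$ if and only if $\rho$ lifts to $\U$. (Conventions differ by a sign, which does not affect our statements.) The product is \emph{defined} if a defining system exists. Two defining systems are \emph{equivalent} if they are conjugate under $N$.

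Consider inversion, followed by reflection in the antidiagonal and conjugation by ${\rm diag}((-1)^i)$. This automorphism of $\U$ reverses the order of the $\chi_i$, exchanges rows and columns, and preserves values up to sign. We call it the \emph{mirror symmetry}.

Let $B$ be an abelian normal subgroup of a finite group $E$. A homomorphism $G\to E/B$ lifts to $E$ if and only if its obstruction class in $H^2(G,B)$ is zero \cite[Proposition 3.5.9]{NSW}. If $\rho$ is one lift, then the lifts are the \emph{twists} $c\rho$ with $c\in Z^1(G,B)$. Cohomologous cocycles correspond to $B$-conjugate lifts.

For $0\leq i<j\leq n$, let $B_{ij}$ be the group of matrices in $N$ whose non-zero off-diagonal entries lie in positions $(k,l)$ with $k\leq i$ and $l\geq j$. It is elementary abelian and normal in $\bar\U$.

Fix a defining system $\rho$. For $0\leq a\leq b\leq n$ with $(a,b)\neq(0,n)$, let $V(a,b)$ be the $G$-module with basis $e_a,\ldots,e_b$ and action $ge_j=\sum_{a\leq i\leq j}\rho_{ij}(g)e_i$. We put $V(a,b)=0$ if $a>b$. A star denotes the $\F_p$-dual. If $\chi_{a+1},\ldots,\chi_b$ are non-zero, then every vector outside $V(a,b-1)$ generates $V(a,b)$, and $e_b^*$ spans the invariants of $V(a,b)^*$.

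Put $M=V(1,n-1)$. The first row and the last column of $\rho$ give cocycles
\[
x(g)=\Big(\sum_{i=1}^{n-1}\rho_{0i}(g)e_i^*\Big)\circ g^{-1}\in M^*,\qquad y(g)=\sum_{i=1}^{n-1}\rho_{in}(g)e_i\in M,
\]
and $\val(\rho)=[x\cup y]$. Twisting by a cocycle with values in $B_{02}=V(2,n-1)^*$ adds this cocycle to $x$ and changes neither $M$ nor $y$. In the same way, a cocycle with values in $B_{n-2,n}=V(1,n-2)$ is added to $y$.

Let $P\subset\U$ be the abelian normal subgroup generated by $f=1+E_{0,n-1}$ and the elements $1+E_{in}$, $0\leq i\leq n-2$. We write it additively and identify $1+E_{in}$ with $e_i$. Then $V(0,n-2)$ is a submodule of $P$, and
\[
Z=\F_pe_0,\qquad gf=f-\chi_n(g)e_0,\qquad P/Z=V(1,n-2)\oplus\F_pf.
\]
For $n=3$ this is the kernel used in \cite{MT1}. Subgroups of this shape also occur in \cite[Section 5]{HaW}. Note that
\begin{equation}\label{eq:fixed}
\text{if }\chi_1(g)\neq0,\text{ then $g$ fixes }f+\frac{\chi_n(g)}{\chi_1(g)}\,e_1.
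\end{equation}

\begin{lem}\label{lem:P}
The connecting map $H^1(G,P/Z)\to H^2(G,Z)$ sends $(\eta,\theta f)$ to $x\cup\eta+\theta\cup\chi_n$. A class $\alpha\in H^2(G,\F_p)$ is the value of a twist of $\rho$ by a cocycle with values in $P/Z$ if and only if $\alpha-\val(\rho)$ maps to $0$ in $H^2(G,P)$.
\end{lem}
\begin{proof}
The coboundary of the obvious lift of $(\eta,\theta f)$ is $(x\cup\eta-\chi_n\cup\theta)e_0$. This gives the first assertion. The twist replaces $(x,y)$ by $(x+\theta e_{n-1}^*,y+\eta)$. As $e_{n-1}^*$ kills the values of $\eta$, this adds $x\cup\eta+\theta\cup\chi_n$ to the value. The second assertion now follows from the long exact cohomology sequence.
\end{proof}

\section{The computation of some cohomology groups}\label{sec:H1}

For a finite $\F_p[G]$-module $B$, let $H^1_*(G,B)$ be the group of classes which vanish on every procyclic subgroup of $G$. A cocycle $\varphi$ represents such a class if and only if $\varphi(g)\in(g-1)B$ for all $g\in G$. For a Galois module $B$ we put $B^\vee=\Hom(B,\mu_p)$. We identify $B^\vee$ with $B^*$ when the base field contains $\zeta_p$.

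\begin{lem}\label{lem:easy}
\begin{enumerate}
\item Every class in $H^1_*(G,B)$ is inflated from the image of $G$ in $\GL(B)$. If this image is cyclic, then $H^1_*(G,B)=0$.
\item Suppose that $\zeta_p\notin K$ and that $G_K$ acts on $B$ through a $p$-group. Let $H$ be the kernel of the action on $B\oplus\mu_p$. Then $H^i(G_K/H,B^\vee)=0$ for all $i\geq0$. In particular $H^1_*(G_K,B^\vee)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is immediate. In (2), $G_K/H$ is the direct product of a $p$-group and $\Gal(K(\zeta_p)/K)$. The second factor has order prime to $p$ and fixes no non-zero element of $B^\vee$.
\end{proof}

In the rest of this section we fix a defining system $\rho$ of $G$ and a module $W=V(a,b)$ with $a<b$. Let $J=V(b-1,b)$, so that $J^*\subset W^*$. Let $\Lambda$ be the image of
\[
H^1(G/\ker\chi_b,J^*)\longrightarrow H^1(G,W^*),
\]
and let $R=\{1+u\otimes e_b^*:u\in V(a,b-2)\}\subset\GL(W)$.

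\begin{lem}\label{lem:column}
Let $\varphi\in Z^1(G,W^*)$. Assume that:
\begin{enumerate}
\item[(i)] $\varphi(g)\in(g-1)W^*$ for all $g$ in some subset of $G$ whose image in $\GL(W)$ generates $R$;
\item[(ii)] $\varphi(g)(w)=0$ whenever $w\in e_b+V(a,b-1)$ and $gw=w$.
\end{enumerate}
Then the class of $\varphi$ lies in $\Lambda$.
\end{lem}
\begin{proof}
Both conditions depend only on the class of $\varphi$. By (ii), $\varphi$ vanishes on the kernel of the action. So we may assume that $G\subset\GL(W)$, and then $R$ is a normal subgroup of $G$.

For $r\in R$ we have $(r-1)W^*\subset\F_pe_b^*$. Hence (i) shows that $\varphi|_R$ is a homomorphism $R\simeq V(a,b-2)\to\F_pe_b^*$. Every such homomorphism is the coboundary of a linear form on $W$, so we may assume that $\varphi|_R=0$. Then $\varphi$ is constant on the cosets of $R$ and takes values in $(W^*)^R=J^*$.

Let $g\in\ker\chi_b$ and $w=e_b+\lambda e_{b-1}$ with $\lambda\in\F_p$. Since $gw-w\in V(a,b-2)$, some element of $Rg$ fixes $w$. By (ii) we get $\varphi(g)(w)=0$ for every $\lambda$, and so $\varphi(g)=0$.
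\end{proof}

We call a defining system \emph{$b$-special} if there is an index $a'$ with $0\leq a'\leq b-2$ such that:
\begin{itemize}
\item $\rho_{ij}=0$ for $i<a'\leq j$;
\item $\chi_{a'+1},\ldots,\chi_b$ are non-zero;
\item $\rho_{b-2,b}$ does not vanish identically on $\ker\chi_b$.
\end{itemize}

\begin{lem}\label{lem:beta}
If $p=2$ or $\chi_b=0$, then $\Lambda=0$. Otherwise $\Lambda$ is spanned by the class of a cocycle $\beta\colon G/\ker\chi_b\to J^*$ with $\beta(g)(e_{b-1})=\chi_b(g)$, and the following hold.
\begin{enumerate}
\item If some $g\notin\ker\chi_b$ fixes $e_{b-1}\in W$, then $\beta\notin H^1_*(G,W^*)$.
\item Suppose that $b\geq a+2$ and that $\chi_{b-1}$ is a non-zero multiple of $\chi_b$. Then $\beta\in H^1_*(G,W^*)$, and $\beta$ maps to $0$ in $H^1(G,V(a,b-1)^*)$. Moreover, $\beta$ is non-zero in $H^1(H,W^*)$ for every closed subgroup $H$ such that $\rho|_H$ is equivalent to a $b$-special system.
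\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\chi_b\neq0$. If $p=2$, then $J^*$ is a free module over $\F_2[G/\ker\chi_b]$. If $p$ is odd, then the norm kills $J^*$, so $H^1(G/\ker\chi_b,J^*)\simeq J^*/\F_pe_b^*$. This proves the first assertions. Part (1) holds because every element of $(g-1)W^*$ kills the vectors fixed by $g$.

For (2), write $\chi_{b-1}=c\chi_b$. We have
\[
(g-1)e_{b-2}^*=-\chi_{b-1}(g)e_{b-1}^*+\big(\chi_{b-1}(g)\chi_b(g)-\rho_{b-2,b}(g)\big)e_b^*.
\]
Hence $\beta$ is cohomologous to a cocycle $\psi e_b^*$, where $\psi$ is a character equal to $-c^{-1}\rho_{b-2,b}$ on $\ker\chi_b$. This cocycle vanishes on $V(a,b-1)$. If $\chi_b(g)=0$ then $\beta(g)=0$, and if $\chi_b(g)\neq0$ then $e_b^*\in(g-1)W^*$. Thus $\beta\in H^1_*(G,W^*)$.

Conjugation by $N$ changes neither $J$ nor $\beta$. So for the last assertion we may assume that $\rho|_H$ is $b$-special. Put $k=\max(a,a')$. Then $e_k,\ldots,e_b$ span an $H$-submodule $V(k,b)$ of $W$. Suppose that $\psi e_b^*$ is the coboundary of $\ell\in W^*$ on $H$. Then $\ell$ is $H$-invariant on $V(k,b-1)$, so it is a multiple of $e_{b-1}^*$ there. It follows that $\psi|_H$ is a multiple of $\chi_b|_H$. This contradicts the third condition in the definition of a $b$-special system.
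\end{proof}

We say that $W$ is \emph{full} if the image of $G$ in $\GL(W)$ contains all upper triangular unipotent matrices whose first superdiagonal is zero.

\begin{cor}\label{cor:full}
Suppose that $W$ is full. If $p$ is odd, $b\geq a+2$, and $\chi_{b-1},\chi_b$ are non-zero and proportional, then $H^1_*(G,W^*)=\F_p\beta$. In all other cases $H^1_*(G,W^*)=0$.
\end{cor}
\begin{proof}
Lemma~\ref{lem:column} gives $H^1_*(G,W^*)\subset\Lambda$, so we may assume that $p$ is odd and $\chi_b\neq0$. The first case is then Lemma~\ref{lem:beta}(2). If $b=a+1$, then Lemma~\ref{lem:beta}(1) applies at once. In the remaining case there is $g$ with $\chi_{b-1}(g)=0\neq\chi_b(g)$. By fullness we can choose such a $g$ fixing $e_{b-1}$, and Lemma~\ref{lem:beta}(1) applies again.
\end{proof}

\section{Localization maps}\label{sec:PT}

We fix a decomposition group $G_v=G_{K_v}\subset G_K$ at each place $v$. Let $B$ be a finite $\F_p[G_K]$-module. A class in $H^1(K_v,B)$ is \emph{unramified} if it vanishes on the inertia group, which is all of $G_v$ when $v$ is archimedean. Let $\bP(B)$ be the restricted product of the groups $H^1(K_v,B)$. Let $\Sha^i(B)$ be the kernel of the localization map on $H^i(K,B)$. For $\gamma\in\bP(B)$ and $\varphi\in H^1(K,B^\vee)$, put
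\[
(\gamma,\varphi)=\sum_v\inv_v(\gamma_v\cup\varphi_v)\in\tfrac1p\mathbb Z/\mathbb Z=\F_p.
\]
We use the following parts of Poitou--Tate duality \cite[Theorems 8.6.7 and 8.6.10]{NSW}.
\begin{itemize}
\item $\Sha^2(B)$ is dual to $\Sha^1(B^\vee)$, functorially in $B$.
\item $\bP(B)$ and $\bP(B^\vee)$ are Pontryagin dual. The images of $H^1(K,B)$ and $H^1(K,B^\vee)$ are exact annihilators of each other.
\item Every linear form on $H^1(K,B^\vee)/\Sha^1(B^\vee)$ is $(\gamma,\cdot)$ for some $\gamma\in\bP(B)$.
\end{itemize}
We also use that, by Chebotarev's theorem, a class which vanishes at a set of places of density one belongs to $H^1_*$.

Let $S$ and $T$ be disjoint sets of places, with $S$ finite. Let $\Sel(S,T)$ be the group of those $\varphi\in H^1(K,B^\vee)$ which vanish at every place of $T$ and are orthogonal to the unramified classes at every place outside $S\cup T$. This group is finite, because its elements are unramified outside a fixed finite set.

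\begin{lem}\label{lem:approx}
Suppose that $\gamma\in\bP(B)$ is orthogonal to $\Sel(S,T)$. Then there is $c\in H^1(K,B)$ such that $c_v=\gamma_v$ for $v\in S$ and $c_v-\gamma_v$ is unramified for $v\notin S\cup T$.
\end{lem}
\begin{proof}
The elements of $\bP(B)$ which are zero on $S$ and unramified outside $S\cup T$ form an open subgroup. Its sum with the image of $H^1(K,B)$ is open, hence closed. The annihilator of this sum is the image of $\Sel(S,T)$, so the sum contains $\gamma$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $0\to D\to B\to Q\to0$ be an exact sequence of finite $\F_p[G_K]$-modules. Let $\varepsilon\in H^2(K,D)$ and $\gamma\in\bP(Q)$ satisfy $\partial\gamma_v=\varepsilon_v$ for all $v$. Suppose that every element of $\Sha^1(B^\vee)$ is the image of some $\varphi\in H^1(K,Q^\vee)$ with $(\gamma,\varphi)=0$. Then $\varepsilon$ maps to $0$ in $H^2(K,B)$.
\end{lem}
\begin{proof}
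The kernel of $H^1(K,Q^\vee)\to H^1(K,B^\vee)$ consists of the classes $\partial h$ with $h\in H^0(K,D^\vee)$. For these classes the reciprocity law gives $(\gamma,\partial h)=\pm\sum_v\inv_vh(\varepsilon)=0$. Hence $(\gamma,\cdot)$ vanishes on the whole preimage of $\Sha^1(B^\vee)$. It is therefore induced by a linear form on $H^1(K,B^\vee)/\Sha^1(B^\vee)$, that is, by some $\delta\in\bP(B)$.

The difference between $\gamma$ and the image of $\delta$ is orthogonal to $H^1(K,Q^\vee)$. So it comes from a class $\gamma'\in H^1(K,Q)$, and $\varepsilon-\partial\gamma'\in\Sha^2(D)$. The hypothesis also implies that $\Sha^1(B^\vee)\to\Sha^1(D^\vee)$ is zero. Hence the dual map $\Sha^2(D)\to\Sha^2(B)$ is zero, and the lemma follows.
\end{proof}

The next lemma is a version for modules of the usual governing field argument (compare \cite[Section 1]{MMRT}). For $b\in B$, let $K_b$ be the fixed field of the stabilizer of $b$. Restriction followed by evaluation at $b$ gives a map
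\[
\res_b\colon H^1(K,B^\vee)\to H^1(K_b,\mu_p).
\]
Its kernel depends only on the orbit of $b$, and it contains $\Sha^1(B^\vee)$ by Lemma~\ref{lem:easy}(1). If $b_1,\ldots,b_s$ generate the module $B$, then a class killed by all $\res_{b_i}$ vanishes on the kernel of the action on $B\oplus\mu_p$.

\begin{lem}\label{lem:count}
Let $S,T$ be disjoint finite sets of places and let $b_1,\ldots,b_s\in B$. Suppose that every class in $H^1(K,B^\vee)$ which vanishes on $T$ and is killed by all $\res_{b_i}$ lies in $\Sha^1(B^\vee)$. Then for each $\gamma\in\bP(B)$ there are finite places $q_1,\ldots,q_s$, outside any given finite set, such that the conclusion of Lemma~\ref{lem:approx} holds with $T$ replaced by $T\cup\{q_1,\ldots,q_s\}$.
\end{lem}
\begin{proof}
On $\Sel(S,T)$ the form $(\gamma,\cdot)$ kills the common kernel of the maps $\res_{b_i}$. So it equals $\sum_i\ell_i\circ\res_{b_i}$, where $\ell_i$ is a linear form on a finite subgroup of $H^1(K_{b_i},\mu_p)$. This subgroup injects into the group of $\mu_p$-valued characters of $G_{K_{b_i}(\zeta_p)}$. By Chebotarev's theorem, $\ell_i$ is evaluation at the Frobenius element of each of infinitely many places of $K_{b_i}(\zeta_p)$. Let $q_i$ be the place of $K$ below one of them. If $\varphi\in\Sel(S,T)$ vanishes at $q_i$, then $\ell_i(\res_{b_i}\varphi)=0$. Thus $\gamma$ is orthogonal to $\Sel(S,T\cup\{q_1,\ldots,q_s\})$.
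\end{proof}

\section{Embedding problems with local conditions}\label{sec:EP}

In this section $n\geq4$, and $\chi_1,\ldots,\chi_n\in H^1(G_K,\F_p)$ are fixed. Let $L$ be the fixed field of $\bigcap_i\ker\chi_i$. We call a place \emph{split} if it splits completely in $L$. A \emph{global system} is a defining system for $G_K$, and a \emph{local system} at $v$ is a defining system for $G_v$.

For $1\leq j\leq n$, let $N_j\subset N$ be the group of matrices whose non-zero off-diagonal entries lie in positions $(k,l)$ with $l-k\geq4$ and $l>j$. These groups are normal in $\bar\U$, and $N_n=1$. The group $N/N_1$ is elementary abelian.

\begin{prop}\label{prop:columns}
Let $r\colon G_K\to\bar\U/N_1$ be a homomorphism with first superdiagonal $\chi_1,\ldots,\chi_n$. Let $S$ be a finite set of places containing the non-split places at which $r$ is ramified. For each $v\in S$ let $\rho_v$ be a local system, and assume that $\rho_v$ lifts $r|_{G_v}$ if $v$ is not split. Then some global system is equivalent to $\rho_v$ at every $v\in S$.
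\end{prop}
\begin{proof}
We add to $S$ the remaining places at which $r$ is ramified, with $\rho_v$ trivial. For each generator $1+E_{kl}$ of $N$ (so $l-k\geq2$) we also add a finite split place, with $\rho_v$ unramified and sending Frobenius to this generator. We prove the following statement by induction on $j$.

\smallskip
$(*_j)$ \emph{There are a homomorphism $r\colon G_K\to\bar\U/N_j$ with first superdiagonal $\chi_1,\ldots,\chi_n$, a finite set $S_j\supset S$ outside which $r$ is unramified, and local systems $\rho_v$ for $v\in S_j$, with the following properties. For $v\in S$, $\rho_v$ is equivalent to the given system. For non-split $v$, $\rho_v$ lifts $r|_{G_v}$. For split $v$, $\rho_v$ agrees with $r|_{G_v}$ in the columns $0,\ldots,j$.}
\smallskip

The statement $(*_1)$ holds, and $(*_n)$ implies the proposition. Assume $(*_{j-1})$, where $2\leq j\leq n$. Let $E=\bar\U/N_j$, let $B$ be the image of $B_{j-2,j}$ in $E$, and let $D=N_{j-1}/N_j$. Thus $B$ consists of the part of column $j$ in rows $\leq j-2$, together with the entry $(j-2,j+1)$ if $j<n$. Its subgroup $D$ is the part of column $j$ in rows $\leq j-4$.

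\emph{Step 1: the dual classes.} As a $G_L$-module, $B$ is $V(0,j-2)\oplus\F_p$ if $j<n$, and $V(1,n-2)$ if $j=n$. A generating set of a finite $p$-group still generates when its elements are replaced by conjugates. Hence the places added above ensure that $V(0,j-2)$ is full as a $G_L$-module. It follows that $(B^\vee)^{G_L}\subset(B/D)^\vee$ and $H^1_*(G_L,B^\vee)=0$. Here we use Corollary~\ref{cor:full} and Lemma~\ref{lem:easy}(1) if $\zeta_p\in K$, noting that the $\chi_i$ vanish on $G_L$. If $\zeta_p\notin K$ we use Lemma~\ref{lem:easy}(2) over $L$.

The places of $L$ above split places have density one. So the inflation-restriction sequence gives:

\smallskip
$(\dagger)$ \emph{A class $\varphi\in H^1(K,B^\vee)$ which vanishes at almost all split places is the image of a class $\tilde\varphi\in H^1(K,(B/D)^\vee)$ which vanishes at all split places.}
\smallskip

\emph{Step 2: local solutions.} We define homomorphisms $s_v\colon G_v\to E$. If $v\notin S_{j-1}$, let $s_v$ be an unramified lift of $r|_{G_v}$. If $v\in S_{j-1}$ is not split, let $s_v=\rho_v\bmod N_j$. If $v\in S_{j-1}$ is split, take the columns $0,\ldots,j$ of $s_v$ from $\rho_v$ and the remaining entries from $r$. This is a homomorphism, because the remaining entries lie on the first three superdiagonals and are additive on $N$.

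In each case $s_v\equiv r|_{G_v}$ modulo $B$. Write $s_v\bmod D=\gamma_v\,r|_{G_v}$ with $\gamma_v\in Z^1(G_v,B/D)$. Then $\gamma_v=0$ except at finitely many split places. Hence $(\gamma,\tilde\varphi)=0$ for every $\tilde\varphi$ as in $(\dagger)$.

\emph{Step 3: a global solution.} Let $\varepsilon\in H^2(K,D)$ be the obstruction to lifting $r$ to $E$. Since $\gamma_v\,r|_{G_v}$ lifts, we have $\varepsilon_v=\partial\gamma_v$, for a suitable choice of the sign of $\varepsilon$. By Lemma~\ref{lem:lift}, $\varepsilon$ maps to $0$ in $H^2(K,B)$. Thus $r\bmod B$ lifts to a homomorphism $r'\colon G_K\to E$.

Write $s_v=\delta_v\,r'|_{G_v}$. This defines $\delta\in\bP(B)$, whose image in $\bP(B/D)$ differs from $\gamma$ by a global class. Therefore $(\delta,\varphi)=(\gamma,\tilde\varphi)=0$ for every $\varphi$ as in $(\dagger)$. We apply Lemma~\ref{lem:approx} to $\delta$ and the set $S_{j-1}$, with $T$ the set of all other split places. It gives a twist $r''=cr'$ which is $B$-conjugate to $s_v$ at each $v\in S_{j-1}$ and is unramified at all other non-split places.

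For $v\in S_{j-1}$, conjugate $\rho_v$ by a lift to $N$ of the corresponding element of $B$. Let $S_j$ be the union of $S_{j-1}$ and the set of places where $r''$ is ramified. A new place $v$ is split. We define $\rho_v$ there by taking the columns $0,\ldots,j$ from $r''$ and the other columns from the identity matrix. Then $r''$ satisfies $(*_j)$.
\end{proof}

The pigeonhole argument in the next proof is the one behind Harari's formal lemma~\cite{Ha}.

\begin{prop}\label{prop:families}
Let $\rho$ be a global system and $S$ a finite set of places. Let $\sF_1,\ldots,\sF_m$ be families of local systems, each indexed by an infinite set of places. Then there is a global system which is equivalent to $\rho$ at every place of $S$ and which, for each $i$, is equivalent to a member of $\sF_i$ at some place outside $S$.
\end{prop}
\begin{proof}
We may assume that $\rho$ is unramified outside $S$. Let $A=N/N_1$, on which $G_L$ acts trivially. Let $\Phi$ be the kernel of $H^1(K,A^\vee)\to H^1(L,A^\vee)$. This group is finite. By Lemma~\ref{lem:easy}(1) it contains every class which vanishes at almost all split places.

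Modulo $N_1$, a local system at $w$ is the twist of $\rho|_{G_w}$ by a cocycle $\gamma_w\in Z^1(G_w,A)$, and $\gamma_w$ defines a linear form on $\Phi$. In each family choose $p$ members which define the same form, in such a way that the $mp$ places involved are distinct and lie outside $S$. Let $S'$ be the union of $S$ and these $mp$ places. Put $\gamma_v=0$ at every place other than the chosen ones. Then $\gamma$ is orthogonal to $\Phi$.

Apply Lemma~\ref{lem:approx} to $S'$, with $T$ the set of split places outside $S'$. We obtain a twist $r$ of $\rho\bmod N_1$ which is unramified at the non-split places outside $S'$. At each place of $S'$, it is lifted by a system equivalent to the desired one. Now apply Proposition~\ref{prop:columns}.
\end{proof}

\begin{cor}\label{cor:rich}
Let $\rho$ be a global system and $S$ a finite set of places. There is a global system, equivalent to $\rho$ at every place of $S$, with the following property. For each field $K\subset K'\subset L$ and each $W=V(a,b)$ with $0\leq a<b\leq n-2$, no non-zero class in $H^1(K',W^\vee)$ vanishes at all places not above $S$. In particular the map
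\[
H^1(K',W)\longrightarrow\prod_{w\text{ above }S}H^1(K'_w,W)
\]
is surjective.
\end{cor}
\begin{proof}
The last assertion follows from the first by Lemma~\ref{lem:approx}. If $\zeta_p\notin K$, the first assertion follows from Lemma~\ref{lem:easy}(2). So assume that $\zeta_p\in K$. We apply Proposition~\ref{prop:families} to two kinds of families.

For each generator $1+E_{kl}$ of $N$, take the unramified systems at finite split places which send Frobenius to this generator. These families make $W$ full over $L$, and hence over $K'$.

Next let $2\leq b\leq n-2$ and $\sigma\in\Gal(L/K)$ satisfy $\chi_{b-1}(\sigma)\chi_b(\sigma)\neq0$. We construct a $b$-special system at each finite place $w\nmid p$ which is unramified in $L$ and has Frobenius $\sigma$. Let $\chi_{a'+1},\ldots,\chi_{b'}$ be the maximal string of consecutive characters which contains $\chi_b$ and whose terms are non-zero at $\sigma$. Take an unramified representation of $G_w$ on $e_{b-2},e_{b-1},e_b$ with superdiagonal $\chi_{b-1},\chi_b$, and add a ramified character to its corner entry.

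Suppose that this representation has been extended to $V(b-2,l)$ with $b\leq l<b'$. The obstruction to adding a column with last entry $\chi_{l+1}$ lies in $H^2(G_w,V(b-2,l-1))$. By local duality this group maps isomorphically to $H^2(G_w,\F_pe_{l-1})$. The image of the obstruction is $\chi_l\cup\chi_{l+1}$, which is zero because both characters are unramified. So we can add columns up to $b'$. By mirror symmetry we can then add rows in the same way until we reach $V(a',b')$. Its direct sum with unramified representations on the indices $<a'$ and $>b'$ gives a $b$-special system.

Take the global system given by Proposition~\ref{prop:families}. Suppose that $H^1_*(G_{K'},W^*)\neq0$. By Corollary~\ref{cor:full} this group is spanned by $\beta$, and $\chi_{b-1},\chi_b$ are non-zero and proportional on $G_{K'}$. Choose $\sigma\in\Gal(L/K')$ with $\chi_b(\sigma)\neq0$. The place $w\notin S$ supplied by the family attached to $(b,\sigma)$ splits completely in $K'$. By Lemma~\ref{lem:beta}(2), $\beta$ is non-zero on $G_w\subset G_{K'}$.
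\end{proof}

\section{Values of Massey products over local and global fields}\label{sec:values}

Let $F$ be a completion of $K$ with $H^2(F,\F_p)\neq0$. Then $\zeta_p\in F$ and $H^2(F,\F_p)\simeq\F_p$. For every finite $\F_p[G_F]$-module $X$, the cup product pairs $H^1(F,X)$ perfectly with $H^1(F,X^*)$.

Let $\rho$ be a defining system for $G_F$, and let $I_i$ be the image of $H^1(F,V(1,i))$ in $H^1(F,M)$. Then $I_i^\perp$ is the kernel of $H^1(F,M^*)\to H^1(F,V(1,i)^*)$, which is the image of $H^1(F,V(i+1,n-1)^*)$. In particular $x\in I_1^\perp$ if and only if $\chi_1=0$.

We call $\rho$ \emph{flexible} if $\chi_n\neq0$ or $x\notin I_{n-2}^\perp$. This holds if $\chi_1\neq0$. Flexibility and the dimensions of the spaces $I_i$ depend only on the equivalence class of $\rho$.

\begin{lem}\label{lem:flex}
If $\rho$ is flexible, then $H^2(F,Z)\to H^2(F,P)$ is zero. Otherwise $\val(\rho)=0$. In both cases $\val(\rho)$ maps to $0$ in $H^2(F,P)$.
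\end{lem}
\begin{proof}
If $\rho$ is flexible, the connecting map of Lemma~\ref{lem:P} is non-zero, hence surjective. Otherwise $y\in I_{n-2}$ and $x\in I_{n-2}^\perp$.
\end{proof}

\begin{lem}\label{lem:sweep}
Let $1\leq a<b\leq n-1$, and assume that $\chi_i^\perp=\F_p\chi_{i+1}$ in $H^1(F,\F_p)$ for $a<i<b$. Then $H^1(F,V(a,b-1))$ and $H^1(F,\F_pe_a)$ have the same image in $H^1(F,V(a,b))$. Dually, a class in $H^1(F,V(a,b)^*)$ which restricts to zero on $\F_pe_a$ also restricts to zero on $V(a,b-1)$.
\end{lem}
\begin{proof}
Let $\eta\in Z^1(F,V(a,i))$ with $a<i<b$. Its $e_i$-coordinate is a character orthogonal to $\chi_i$, so it equals $\lambda\chi_{i+1}$ for some $\lambda\in\F_p$. Subtracting the coboundary of $\lambda e_{i+1}$, we obtain a cocycle with values in $V(a,i-1)$. The lemma follows by descending induction on $i$.
\end{proof}

The existence of $\rho$ implies that $\chi_i\cup\chi_{i+1}=0$. Hence the equality $\chi_i^\perp=\F_p\chi_{i+1}$ holds in the following two situations. In the first, $F$ is non-archimedean of residue characteristic $\neq p$, so that $\dim H^1(F,\F_p)=2$, and both characters are non-zero. In the second, $F$ is real and the two characters are not both zero, so that exactly one of them is non-zero.

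\begin{lem}\label{lem:rank}
Suppose that $F$ is non-archimedean, $n\geq4$, and $I_{n-2}=I_1$. Then the residue characteristic is not $p$, and $\dim H^0(F,V(2,n-1))=1$. Moreover, either $\chi_{n-1}=0$ or all of $\chi_2,\ldots,\chi_{n-1}$ are non-zero.
\end{lem}
\begin{proof}
Write $h^i(X)=\dim H^i(F,X)$. Let $d=[F:\Q_p]$ if the residue characteristic is $p$, and $d=0$ otherwise. Local duality and the Euler characteristic formula give $h^1(X)=h^0(X)+h^0(X^*)+d\dim X$. The cohomology sequences of $\F_pe_1\subset M$ and $\F_pe_{n-1}^*\subset M^*$ give
\begin{align*}
\dim I_1&=1+d+h^0(M)-h^0(V(2,n-1)),\\
\dim I_{n-2}^\perp&=1+d+h^0(M^*)-h^0(V(1,n-2)^*).
\end{align*}
Subtracting both from $h^1(M)$, we find
\[
\dim I_{n-2}/I_1=(n-3)d+\big(h^0(V(2,n-1))-1\big)+\big(h^0(V(1,n-2)^*)-1\big).
\]
The three terms are non-negative, so they all vanish.

Suppose that $\chi_{n-1}\neq0$ and that $\chi_j=0$ for some $2\leq j\leq n-2$. Take the largest such $j$. The module $V(j-1,n-1)$ is an extension of $V(j,n-1)$ by $\F_p$, and its class in $H^1(F,V(j,n-1)^*)$ restricts to zero on $\F_pe_j$. By Lemma~\ref{lem:sweep} it restricts to zero on $V(j,n-2)$. Hence $V(j-1,n-2)\simeq\F_p\oplus V(j,n-2)$. This module is a quotient of $V(1,n-2)$, so $h^0(V(1,n-2)^*)\geq2$, a contradiction.
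\end{proof}

\begin{prop}\label{prop:flex}
Suppose that $\langle\chi_1,\ldots,\chi_n\rangle$ is defined over $K$. Let $S$ be a finite set of places $v$ which are not rigid and satisfy $H^2(K_v,\F_p)\neq0$. Then some defining system for $G_K$ is flexible at every place of $S$.
\end{prop}
\begin{proof}
Let $\rho$ be a defining system and $v\in S$. It is enough to make $\rho$ flexible at $v$ without changing its equivalence class at the other places of $S$. We may assume that $\chi_1$ and $\chi_n$ vanish at $v$. Then $n\geq4$, since $v$ is not rigid. We first arrange that $I_{n-2}\neq I_1$ at $v$.

Suppose that $v$ is real. Then $\chi_j$ and $\chi_{j+1}$ vanish at $v$ for some $2\leq j\leq n-2$. Replacing by zero the entries of $\rho|_{G_v}$ in positions $(k,l)$ with $k<j\leq l$ is a twist by a cocycle with values in $B_{j-1,j}$. As $G_v$ is cyclic, every class in $H^1_*(G_K,B_{j-1,j}^\vee)$ vanishes at $v$. So Lemma~\ref{lem:approx}, with $T$ the complement of $S$, extends this cocycle to a global one whose class vanishes at the other places of $S$. We twist by it, and repeat the procedure with $B_{j,j+1}$. Now row $j$ and column $j$ of $\rho|_{G_v}$ are those of the identity matrix. Hence $I_j\neq I_{j-1}$.

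Suppose that $v$ is finite and that $I_{n-2}=I_1$. Since $v$ is not rigid, Lemma~\ref{lem:rank} shows that $\chi_{n-1}$ vanishes at $v$. Replace $\rho$ by a system as in Corollary~\ref{cor:rich}. Column $n-1$ of $\rho|_{G_v}$ gives a cocycle $z\in Z^1(G_v,V(0,n-3))$. Let $K'$ be the fixed field of $\ker\chi_n$, so that $G_v\subset G_{K'}$. There is a class in $H^1(K',V(0,n-3))$ which restricts to $-z$ on $G_v$ and vanishes at all the other places above $S$. The map
\[
V(0,n-3)\to B_{n-3,n-1},\qquad u\mapsto1+u\otimes e_{n-1}^*,
\]
is $G_{K'}$-equivariant. We apply this map to our class and corestrict to $K$. The resulting class is the image of $-z$ at $v$, and it vanishes at the other places of $S$. After twisting by a suitable representative, $e_{n-1}$ is fixed by $G_v$. Thus $e_2$ and $e_{n-1}$ are independent invariants of $V(2,n-1)$, and Lemma~\ref{lem:rank} gives $I_{n-2}\neq I_1$.

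Finally, by the mirror image of Corollary~\ref{cor:rich}, we may assume that
\[
H^1(K,V(2,n-1)^*)\longrightarrow\prod_{w\in S}H^1(K_w,V(2,n-1)^*)
\]
is surjective. A twist with values in $B_{02}$ can then replace the class of $x$ at $v$ by any element of $I_1^\perp$, without affecting the other places of $S$. We choose an element outside $I_{n-2}^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $v$ be a rigid place with $H^2(K_v,\F_p)\neq0$. For any defining system for $G_v$ we have $x\in I_1^\perp$ and $y\in I_{n-2}$, and Lemma~\ref{lem:sweep} gives $I_{n-2}=I_1$. So the Massey product over $K_v$ is $\{0\}$. This proves one inclusion.

Conversely, suppose that $\alpha$ vanishes at all rigid places. By mirror symmetry we may assume that $\chi_1\neq0$ or $\chi_n=0$. Let $S$ be the finite set of places where $\alpha_v\neq0$. By Proposition~\ref{prop:flex} there is a defining system $\rho$ which is flexible on $S$. We may also assume that $\Sha^1(W^\vee)=0$, where $W=V(0,n-2)$. This follows from Corollary~\ref{cor:rich} if $n\geq4$, and from Lemma~\ref{lem:easy} if $n=3$.

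We claim that $\Sha^1(P^\vee)=0$. By Lemma~\ref{lem:easy}(2) we may assume that $\zeta_p\in K$. An element of $\Sha^1(P^*)$ restricts to zero on $W$. So it is represented by $\theta f^*$, where $\theta$ is a character and $f^*$ is the linear form with $f^*(W)=0$ and $f^*(f)=1$. As this class lies in $H^1_*$, the form $\theta(g)f^*$ kills every vector fixed by $g$. Taking $g\in\ker\chi_n$, we see that $\theta$ is a multiple of $\chi_n$. If $\chi_n\neq0$, then also $\chi_1\neq0$, so there is $g$ with $\chi_1(g)\chi_n(g)\neq0$. By \eqref{eq:fixed} we have $\theta(g)=0$. Hence $\theta=0$, which proves the claim.

By duality $\Sha^2(P)=0$. By Lemma~\ref{lem:flex}, $\alpha-\val(\rho)$ maps to $0$ in $H^2(K_v,P)$ for every place $v$. It therefore maps to $0$ in $H^2(K,P)$. Lemma~\ref{lem:P} now shows that $\alpha$ is the value of a defining system.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Hasse}]
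This follows from Theorem~\ref{thm:main} and from the fact, shown in its proof, that the local product at a rigid place is $\{0\}$.
\end{proof}

\section{Massey products with restricted ramification}\label{sec:ram}

All auxiliary places in this section are obtained from Chebotarev's theorem. We always choose them finite, distinct, and outside $S$ and any other given finite set. Note that a twist by a class which is unramified at $v$ changes a defining system on the inertia group at $v$ only by conjugation.

\begin{lem}\label{lem:inertia}
Assume that $\zeta_p\in K$. Let $\rho$ be a defining system for $G_K$, and let $j\geq i+2$. There are a place $q$ with $\rho(G_q)=1$ and a class $c\in H^1(K,B_{ij})$, unramified outside $q$, such that $c\rho$ maps the inertia group at $q$ onto the group generated by $1+E_{ij}$.
\end{lem}
\begin{proof}
Choose $q$ such that $\rho(G_q)=1$ and every element of the finite group $\Sel(\emptyset,\emptyset)\subset H^1(K,B_{ij}^\vee)$ vanishes at $q$. Let $\theta$ be a ramified $\F_p$-valued character of $G_q$. Apply Lemma~\ref{lem:approx} with $S=T=\emptyset$, with $\gamma_q=1+\theta E_{ij}$, and with $\gamma_v$ trivial for $v\neq q$.
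\end{proof}

\begin{lem}\label{lem:two}
Let $\rho$ be a defining system for $G_K$ which is unramified outside a finite set $S'$, and let $b_1,b_2\in P$. Let $\sD\supset\Sha^1(P^\vee)$ be the group of classes in $H^1(K,P^\vee)$ which vanish on $S'$ and are killed by $\res_{b_1}$ and $\res_{b_2}$. Suppose that $\sD=\Sha^1(P^\vee)$ and that $\val(\rho)$ maps to $0$ in $H^2(K,P)$. Then there are places $q,q'$ such that the Massey product contains $0$ for $G_{S'\cup\{q,q'\}}$. Both hypotheses hold if $\sD=0$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:P}, $\rho\bmod P$ lifts to a homomorphism $\tilde\rho\colon G_K\to\U$. At each $v\notin S'$ where $\tilde\rho$ is ramified, choose $\gamma_v\in Z^1(G_v,P)$ such that $\gamma_v\tilde\rho|_{G_v}$ is unramified. Put $\gamma_v=0$ elsewhere. Apply Lemma~\ref{lem:count} to the pair of sets $(\emptyset,S')$. It gives $q$, $q'$ and $c$ such that $c\tilde\rho$ is unramified outside $S'\cup\{q,q'\}$.

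If $\sD=0$, then $\Sha^2(P)=0$, and the second hypothesis follows from Lemma~\ref{lem:flex}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
Let $\rho$ be a defining system which is unramified outside $S$. If some $\chi_j$ is zero, then $V(0,j-1)\oplus V(j,n)$ gives a homomorphism $G_S\to\U$ with the required superdiagonal. So we assume that all $\chi_j$ are non-zero. Then $f$ and $e_{n-2}$ generate $P$. Unless stated otherwise, $\sD$ refers to these two generators.

\smallskip
\emph{Case 1: $\zeta_p\notin K$.} With $S'=S$ we have $\sD=0$ by Lemma~\ref{lem:easy}(2). So two places suffice.

\smallskip
\emph{Case 2: $\zeta_p\in K$ and $n=3$.} The group $G_K$ acts on $P$ through $\Gamma=G_K/(\ker\chi_1\cap\ker\chi_3)$. Suppose first that $G_v$ has trivial image in $\Gamma$ for all $v\in S$. Then $\val(\rho)$ vanishes at every place, so $\rho$ lifts to $\U$ over $K$. The proof of Lemma~\ref{lem:two}, applied to $Z$ and its single generator, shows that one place suffices.

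Otherwise the image of $G_v$, for some $v\in S$, contains a subgroup $\Gamma_0$ of order $p$. Take $S'=S$. For any pair of generators of $P$, a class $\varphi\in\sD$ is inflated from $\Gamma$ and vanishes on $\Gamma_0$. If $\Gamma=\Gamma_0$, we conclude that $\sD=0$.

If $\Gamma\simeq\F_p^2$, the formula $(g-1)b=\kappa(g)(b)e_0$ defines an isomorphism $\kappa\colon\Gamma\to(P/Z)^*$, and $\kappa$ is a coboundary in $P^*$. Choose $b_1,b_2\in P$ whose stabilizers $\Gamma_1,\Gamma_2$ have order $p$, with $\Gamma_0,\Gamma_1,\Gamma_2$ distinct. Then $b_1,b_2$ generate $P$, and we use them to define $\sD$. Let $\varphi\in\sD$. For $1\neq g\in\Gamma_i$, the form $\varphi(g)$ kills $P^g$. This is clear for $i=0$, and for $i=1,2$ it holds because the orbit of $b_i$ spans $P^g$. In particular the character $g\mapsto\varphi(g)(e_0)$ is zero, so $\varphi$ is a linear map $\Gamma\to(P/Z)^*$. The endomorphism $\kappa^{-1}\varphi$ of $\Gamma$ preserves three distinct lines, so it is scalar. (This is the argument of \cite[Lemma 5.2]{MT1}.) Thus $\sD=0$, and two places suffice.

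\smallskip
\emph{Case 3: $\zeta_p\in K$ and $n\geq4$.} By Lemma~\ref{lem:inertia}, at the cost of one place $q_0$ we may assume that the image of inertia at $q_0$ is generated by a conjugate of $1+E_{n-4,n-2}$. All $\chi_i$ vanish at $q_0$. Choose a place $q_1$, unramified for $\rho$, whose Frobenius lies outside $\ker\chi_1\cup\ker\chi_n$. All later twists will be unramified at $q_0$, so they preserve these properties. The set $S'$ will consist of $S$, $q_0$, $q_1$ and at most two further places.

Let $W=V(0,n-2)$, and let $\Lambda\subset H^1(K,W^*)$ be as in Section~\ref{sec:H1}. We claim that
\begin{equation}\label{eq:inject}
\text{restriction to $W$ maps $\sD$ injectively into $\Lambda$.}
\end{equation}
Let $\varphi\in\sD$. The conjugates of a generator of the image of inertia at $q_0$ act on $W$ as $1+u\otimes e_{n-2}^*$, where $u$ runs over the orbit of a generator of $V(0,n-4)$. So they generate $R$, and condition (i) of Lemma~\ref{lem:column} holds. As $\chi_{n-2}\neq0$, it also follows that the orbit of $e_{n-2}$ is all of $e_{n-2}+V(0,n-3)$. Hence the equation $\res_{e_{n-2}}\varphi=0$ gives condition (ii). Thus $\varphi|_W\in\Lambda$.

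If $\varphi|_W=0$, then $\varphi=\theta f^*$ for a character $\theta$. The equation $\res_f\varphi=0$ shows that $\theta\in\F_p\chi_n$. The vanishing of $\varphi$ at $q_1$, together with \eqref{eq:fixed}, then gives $\theta=0$. This proves \eqref{eq:inject}.

If $p=2$, then $\Lambda=0$, and the four places $q_0,q_1,q,q'$ suffice. Assume now that $p$ is odd, so that $\Lambda=\F_p\beta$. There are three subcases.

\smallskip
(a) \emph{$\chi_{n-3}$ and $\chi_{n-2}$ are not proportional.} Choose $g$ with $\chi_{n-3}(g)=0\neq\chi_{n-2}(g)$. If $n=4$, then $g$ fixes $e_{n-3}$. If $n\geq5$, apply Lemma~\ref{lem:inertia} to $1+E_{n-5,n-3}$, at the cost of a place $q_2$. As above, the conjugates of the inertia group at $q_2$ generate a subgroup which translates $e_{n-3}$ by all of $V(0,n-5)$. The $\chi_i$ vanish on this subgroup, so we may again choose $g$ fixing $e_{n-3}$. By Lemma~\ref{lem:beta}(1) and Chebotarev's theorem, $\beta$ is non-zero at infinitely many places. Add one of them, $q_3$, to $S'$. Then $\sD=0$ by \eqref{eq:inject}.

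\smallskip
(b) \emph{They are proportional and $n=4$.} Now $N$ is elementary abelian. Let $\sigma$ be the image under $\rho$ of Frobenius at $q_1$, and let $b=1+(\sigma-1)^2\in N$. Then $G_{q_1}$ fixes $b$, and the $(0,2)$-entry of $b$ is non-zero. Let $C$ be the permutation $\F_p$-module on the orbit of $b$, with generator $[b]$. By Shapiro's lemma $\res_{[b]}$ is injective on $H^1(K,C^\vee)$.

Let $\theta$ be a ramified character of $G_{q_1}$. By Lemma~\ref{lem:count} there is a class in $H^1(K,C)$ which equals $\theta[b]$ at $q_1$ and is unramified outside $q_1$ and one further place $q_2$. Twist $\rho$ by its image under the natural map $C\to N$. The new system is equivalent at $q_1$ to a $2$-special one. So $\beta$ is non-zero at $q_1$ by Lemma~\ref{lem:beta}(2), and again $\sD=0$.

\smallskip
(c) \emph{They are proportional and $n\geq5$.} Let $W_1=V(1,n-2)$. The cocycle $\beta$ defines a class $\beta_1\in H^1_*(G_K,W_1^*)$ by Lemma~\ref{lem:beta}(2). Let $\beta_P\in H^1(K,P^*)$ be the image of $\beta_1$ under $W_1^*\subset(P/Z)^*\subset P^*$. By \eqref{eq:inject}, every element of $\sD$ has the form $t\beta_P+\theta f^*$. The values of $\beta_P$ kill $f$ and $e_1$, so the argument used for \eqref{eq:inject} gives $\theta=0$. Therefore $\sD\subset\F_p\beta_P$.

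Suppose that $\beta_1$ vanishes at every place. Then $\sD=\Sha^1(P^*)$. Moreover Lemma~\ref{lem:flex} allows us to apply Lemma~\ref{lem:lift} to $Z\subset P$ and $\varepsilon=\val(\rho)$. It shows that $\val(\rho)$ maps to $0$ in $H^2(K,P)$. Thus Lemma~\ref{lem:two} applies.

Suppose instead that $\beta_1$ is non-zero at a place $v$. By Lemma~\ref{lem:easy}(1), $\rho$ is ramified at $v$. Also $v\neq q_0$, since $\chi_{n-2}$ vanishes at $q_0$. So $v\in S$. If $\beta_P$ is non-zero at $v$, then $\sD=0$. Assume that $\beta_P$ vanishes at $v$. The kernel of
\[
H^1(K_v,W_1^*)\oplus H^1(K_v,\F_pf^*)\longrightarrow H^1(K_v,P^*)
\]
is spanned by $(x|_{W_1},-\chi_nf^*)$. Hence $x|_{W_1}$ is a multiple of $\beta_1$ at $v$. By Lemma~\ref{lem:beta}(2), the class $x_v$ restricts to zero on $V(1,n-3)$. So it comes from a class $\xi\in H^1(K_v,C)$, where $C=V(n-2,n-1)^*=B_{0,n-2}$.

The module $C$ is generated by $b=e_{n-2}^*$, and a class killed by $\res_b$ is inflated from $G_K/\ker\chi_{n-1}$. Choose a place $q_2$ at which $\chi_{n-1}$ is non-zero. Such a class is then zero if it vanishes at $q_2$. So Lemma~\ref{lem:count}, applied to the sets $(\{v\},\{q_2\})$, gives a class in $H^1(K,C)$ which equals $-\xi$ at $v$ and is unramified outside $v$, $q_2$ and one further place $q_3$. We twist by this class. Then $W_1$ and $\beta_1$ are unchanged, while $x_v$ becomes zero. The kernel above no longer contains $(\beta_1,0)$. Hence the new class $\beta_P$ is non-zero at $v$, and $\sD=0$.

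\smallskip
In each subcase Lemma~\ref{lem:two} gives a set $T\subset\{q_0,q_1,q_2,q_3,q,q'\}$ with the required property.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tame}]
A Galois $p$-extension of $K$ is tamely ramified if and only if it is unramified at the places above $p$. Let $S$ be the set of places at which a given tame defining system is ramified. Apply Theorem~\ref{thm:ram}, choosing $T$ to contain no place above $p$.
\end{proof}

Finally we show that the bound for triple products cannot be lowered. The computation is an instance of the relation between triple Massey products and R\'edei symbols \cite{Mo,Vo}.

\begin{prop}\label{prop:sharp}
Let $K=\Q$ and $p=2$. There are a finite set $S$ and a triple Massey product which is defined for $G_S$ and which does not contain $0$ for $G_{S\cup\{q\}}$, for any place $q$.
\end{prop}
\begin{proof}
We choose successively distinct primes $\ell_0,\ldots,\ell_4\equiv1\pmod 8$ which are squares modulo each other. Let $\theta_i$ be the character of $\Q(\sqrt{\ell_i})$. By R\'edei \cite{Re}, for each $i\geq1$ there is a unipotent $3\times3$ representation of $G_\Q$ over $\F_2$, unramified outside $\{\ell_0,\ell_i,\infty\}$, with superdiagonal $(\theta_i,\theta_0)$. Let $u_i$ be its corner entry.

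For $1\leq i<j$, the restriction of $u_i$ to $G_{\ell_j}$ is an unramified character. Let $r_{ij}=r_{ji}$ be its value at Frobenius. Since $u_i([g,h])=\theta_i(g)\theta_0(h)+\theta_i(h)\theta_0(g)$, the map $(u_i)_{1\leq i<j}$ sends the commutator subgroup of $G_\Q$ onto $\F_2^{j-1}$. So Chebotarev's theorem allows us to prescribe the $r_{ij}$ when we choose $\ell_j$. We take $r_{12}=r_{34}=1$, and $r_{ij}=0$ for the other pairs.

Let $S=\{\infty,\ell_0,\ldots,\ell_4\}$ and
\[
\chi_1=\sum_ia_i\theta_i=\theta_1+\theta_3+\theta_4,\qquad\chi_2=\theta_0,\qquad\chi_3=\sum_jc_j\theta_j=\theta_2+\theta_3.
\]
The entries $\rho_{02}=\sum_ia_iu_i$ and $\rho_{13}=\sum_jc_j(u_j+\theta_0\theta_j)$ give a defining system $\rho$ for $G_S$. Its value is $\sum_{i,j}a_ic_jm_{ij}$, where
\[
m_{ij}=[\theta_i\cup(u_j+\theta_0\theta_j)+u_i\cup\theta_j].
\]
The class $m_{ij}$ vanishes at $\ell_0$ and $\infty$, where $\theta_i$ and $\theta_j$ vanish. It also vanishes at the remaining places other than $\ell_i$ and $\ell_j$, where all the cochains are unramified. By reciprocity $m_{ii}$ vanishes everywhere, and for $i\neq j$ the invariants of $m_{ij}$ at $\ell_i$ and $\ell_j$ are equal. At the prime with the larger index this invariant, viewed in $\F_2$, is $r_{ij}$. Hence the invariant of $\val(\rho)$ at $\ell_i$ is
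\[
\sum_{j\neq i}(a_ic_j+a_jc_i)r_{ij}=1\qquad(1\leq i\leq4).
\]

Every defining system for $G_{S\cup\{q\}}$ has value $\val(\rho)+\chi_1\cup\xi+\xi'\cup\chi_3$, where $\xi,\xi'$ are quadratic characters unramified outside $S\cup\{q\}$. At $\ell_1,\ell_2,\ell_3$, the characters $\chi_1$ and $\chi_3$ are orthogonal to all the $\theta_i$ and to the characters of conductor dividing $8$. Modulo these characters, $\xi$ and $\xi'$ are multiples of a single character $\theta$. So at these three places the value is $\val(\rho)+(a\chi_1+c\chi_3)\cup\theta$ for some $a,c\in\F_2$. The restrictions of $a\chi_1+c\chi_3$ to the three places are $a\theta_1$, $c\theta_2$ and $(a+c)\theta_3$. One of them is zero, and the value is non-zero at that place.
\end{proof}

\begin{thebibliography}{MMRT}
\bibitem[Dwy]{Dwy} W. G. Dwyer, \emph{Homology, Massey products and maps between groups}, J. Pure Appl. Algebra 6 (1975), 177--190.
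\bibitem[EM1]{EM1} I. Efrat and E. Matzri, \emph{Vanishing of Massey products and Brauer groups}, Canad. Math. Bull. 58 (2015), 730--740.
\bibitem[EM2]{EM2} I. Efrat and E. Matzri, \emph{Triple Massey products and absolute Galois groups}, J. Eur. Math. Soc. 19 (2017), 3629--3640.
\bibitem[GMT]{GMT} P. Guillot, J. Min\'a\v{c} and A. Topaz, \emph{Four-fold Massey products in Galois cohomology}, with an appendix by O. Wittenberg, Compos. Math. 154 (2018), 1921--1959.
\bibitem[HLM]{HLM} O. Hamza, D. Lim and C. Maire, \emph{Massey products and unipotent extensions with restricted ramification}, arXiv:2508.03233.
\bibitem[Ha]{Ha} D. Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. 75 (1994), 221--260.
\bibitem[HaW]{HaW} Y. Harpaz and O. Wittenberg, \emph{The Massey vanishing conjecture for number fields}, Duke Math. J. 172 (2023), 1--41.
\bibitem[HoW]{HoW} M. J. Hopkins and K. G. Wickelgren, \emph{Splitting varieties for triple Massey products}, J. Pure Appl. Algebra 219 (2015), 1304--1319.
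\bibitem[MMRT]{MMRT} C. Maire, J. Min\'a\v{c}, R. Ramakrishna and N. D. T\^an, \emph{On the strong Massey property for number fields}, arXiv:2409.01028.
\bibitem[Ma]{Ma} E. Matzri, \emph{Triple Massey products in Galois cohomology}, arXiv:1411.4146.
\bibitem[MS]{MS} A. Merkurjev and F. Scavia, \emph{The Massey Vanishing Conjecture for fourfold Massey products modulo $2$}, arXiv:2301.09290.
\bibitem[MT1]{MT1} J. Min\'a\v{c} and N. D. T\^an, \emph{Triple Massey products over global fields}, Doc. Math. 20 (2015), 1467--1480.
\bibitem[MT2]{MT2} J. Min\'a\v{c} and N. D. T\^an, \emph{Triple Massey products and Galois theory}, J. Eur. Math. Soc. 19 (2017), 255--284.
\bibitem[MT3]{MT3} J. Min\'a\v{c} and N. D. T\^an, \emph{Triple Massey products vanish over all fields}, J. London Math. Soc. 94 (2016), 909--932.
\bibitem[MTT]{MTT} J. Min\'a\v{c}, N. D. T\^an and N. X. Tho, \emph{Counterexamples to the Massey Vanishing Conjecture for odd primes}, arXiv:2612.45703.
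\bibitem[Mo]{Mo} M. Morishita, \emph{Milnor invariants and Massey products for prime numbers}, Compos. Math. 140 (2004), 69--83.
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, second edition, Grundlehren Math. Wiss. 323, Springer, 2008.
\bibitem[Re]{Re} L. R\'edei, \emph{Ein neues zahlentheoretisches Symbol mit Anwendungen auf die Theorie der quadratischen Zahlk\"orper. I}, J. Reine Angew. Math. 180 (1939), 1--43.
\bibitem[Vo]{Vo} D. Vogel, \emph{On the Galois group of $2$-extensions with restricted ramification}, J. Reine Angew. Math. 581 (2005), 117--150.
\end{thebibliography}

\end{document}
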